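\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\D{{\mathbb{D}}}
\def\Z{{\mathbb{Z}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\O{{\mathcal{O}}}
\def\X{{\mathcal{X}}}
\def\Y{{\mathcal{Y}}}
\def\B{{\mathcal{B}}}
\def\M{{\mathbf{M}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Non-projective limits of Fano manifolds]{Non-projective limits of Fano manifolds of Picard number one}
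\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension at least four, we construct a smooth proper family over a disk whose fibers are Fano manifolds of Picard number one, except for the central fiber, which is not K\"ahler. This gives a negative answer to the question whether global deformations of Fano manifolds of Picard number one are again Fano. The families come from singular projective degenerations, by a bimeromorphic modification of the total space. We finish by showing that the phenomenon already occurs for four-dimensional linear sections of the Grassmannian $\Gr(2,7)$.
\end{abstract}

\maketitle

\section{Introduction} \label{intro}

Let $\X \to \D$ be a proper holomorphic submersion onto a disk. The central fiber $X_0$ is called a smooth limit, or a global deformation, of the fibers $X_t$ with $t \neq 0$. Hironaka \cite{Hir62} showed that a smooth limit of K\"ahler manifolds need not be K\"ahler. His example is made by blow-ups, which provide room for a homological relation among curves of different classes.

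For Fano manifolds of Picard number one, the known results point the other way. A smooth limit of projective spaces is a projective space by Siu \cite{Siu89}, and a smooth limit of quadrics of dimension at least three is a quadric by Hwang \cite{Hw95}. Koll\'ar \cite[\S5.3]{Ko91} and Nakamura \cite{Na96} proved that a Moishezon threefold homeomorphic to $\P^3$, to a quadric, or to a cubic is itself such a threefold. Dorsch \cite{Do14} treated limits of quartic double solids and of intersections of two quadrics in $\P^5$. For all irreducible compact Hermitian symmetric spaces, Hwang and Mok \cite{HM98} proved rigidity under a K\"ahler hypothesis. These results suggest the following question, which is stated in \cite{Do14}: \emph{is every smooth limit of Fano manifolds of Picard number one a Fano manifold?}

We show that the answer is no. Theorem \ref{main} says: \emph{for every $m \geq 2$, there is a smooth limit $X_0$ of $2m$-dimensional Fano manifolds of Picard number one which is not K\"ahler.} The manifold $X_0$ is Moishezon. It contains a copy of $\P^m$ with normal bundle $\Omega^1_{\P^m}$, whose lines are zero in $H_2(X_0,\R)$.

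We do not construct $X_0$ directly. We look for a singular projective degeneration which becomes a smooth family after a bimeromorphic operation on its total space. The operation is described in \S\ref{s1}. It is well known: for $m=1$ it is Atiyah's simultaneous resolution of a node \cite{At58}, and for $m \geq 2$ it appears in Huybrechts' treatment of Mukai flops \cite{Huy97}. Our contribution is to show that it can take place in a family of Fano manifolds with $b_2=1$, where it necessarily destroys projectivity.

The Fano manifolds in Theorem \ref{main} are those used by Ottem and Rennemo \cite{OR24} to produce torsion in $H^3$. They are linear sections of the double symmetric determinantal varieties studied by Hosono and Takagi \cite{HT15}. In \S\ref{s2} we recall, with proofs, the facts that we need about them. In \S\ref{s3} we degenerate them and prove the theorem.

In \S\ref{s4} we give a second example, which depends only on \S\ref{s1}. Its general fiber is a section of $\Gr(2,7)$ by six hyperplanes (Theorem \ref{grass}). Thus non-projective limits occur even for very classical Fano manifolds with torsion-free cohomology. Our method gives no example of odd dimension, and it does not decide the question for homogeneous spaces.

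\subsection*{Notation} We work over $\C$. We write $\D$ for a disk centered at $0$ with coordinate $t$, and we shrink it when needed. For a vector space $V$, the points of $\P(V)$ are the lines in $V$. Preimages and zero loci are taken in the sense of schemes.

\tableofcontents

\section{Segre degenerations and their smooth models} \label{s1}

Fix an integer $m \geq 2$.

\begin{definition} \label{segre}
A \emph{Segre degeneration} is a proper holomorphic map $f \colon \Y \to \D$, from a complex manifold of dimension $2m+1$, such that
\begin{enumerate}
\item The divisor of $f$ is $D_1+D_2$, where $D_1$ and $D_2$ are smooth projective divisors meeting transversally.
\item $D_1 \simeq \P^m \times \P^m$ and $\O_{\Y}(D_2)|_{D_1} \simeq \O(1,1)$.
\end{enumerate}
\end{definition}

Near a point of the central fiber, $f$ is given by $z_1$ or by $z_1z_2$ in suitable coordinates. Since $f$ is proper, after shrinking $\D$ it is a submersion over $\D \setminus \{0\}$. We denote its fibers by $Y_t$.

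We will use the contraction theorem of Nakano and Fujiki \cite{Nak71,FN72}. Let $D$ be a smooth divisor in a complex manifold. Suppose that $D$ is a $\P^k$-bundle over a manifold $E$, and that $\O(D)$ restricts to $\O(-1)$ on each fiber. Then the ambient manifold is the blow-up of a complex manifold along a copy of $E$, with exceptional divisor $D \to E$.

\begin{proposition} \label{model}
Let $f \colon \Y \to \D$ be a Segre degeneration. Then there are a proper holomorphic submersion $\pi \colon \X \to \D$ and a submanifold $E \simeq \P^m$ of $X_0$ such that $\Y$ is the blow-up of $\X$ along $E$. In particular $X_t=Y_t$ for $t \neq 0$. The normal bundle of $E$ in $X_0$ is $\Omega^1_{\P^m}$.
\end{proposition}

\begin{proof}
The divisor $D_1+D_2$ is principal, and so $\O_{\Y}(D_1)|_{D_1} \simeq \O(-1,-1)$. We apply the contraction theorem to the first projection $\pr_1 \colon D_1 \to E=\P^m$, and obtain a manifold $\X$. The function $f$ descends to a proper holomorphic map $\pi \colon \X \to \D$ vanishing on $E$. It is a submersion along $X_0 \setminus E = D_2 \setminus D_1$.

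The conormal bundle of $E$ in $\X$ is
$$N_{E/\X}^{\vee} = {\pr_1}_* \O_{D_1}(-D_1) \simeq \O(1)^{\oplus (m+1)}.$$
Along $E$, the differential $d\pi$ is a section of this bundle. The corresponding section of $\O_{D_1}(-D_1) \simeq \O(1,1)$ is the one induced by $f$. So it is a bilinear form $\beta(y,z)$ with zero divisor $D_1 \cap D_2$.

This form is nondegenerate. Otherwise, nonzero vectors in its left and right kernels would give a singular point of $D_1 \cap D_2$. The value of $d\pi$ at $[y] \in E$ is the linear form $\beta(y,\cdot)$, which is therefore not zero. Hence $\pi$ is a submersion along $E$ as well. Finally, $N_{E/X_0}$ is the kernel of the map $\O(-1)^{\oplus(m+1)} \to \O$ defined by $\beta$. By the Euler sequence this kernel is $\Omega^1_{\P^m}$.
\end{proof}

\begin{corollary} \label{nonkahler}
Assume in addition that $Y_t$ is a Fano manifold with $b_2=1$ for $t \neq 0$. Then $X_0$ is a Moishezon manifold, and the lines of $E$ are zero in $H_2(X_0,\R)$. In particular $X_0$ is not K\"ahler, and so it is neither projective nor Fano.
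\end{corollary}

\begin{proof}
By Ehresmann's theorem, $X_0$ is diffeomorphic to $X_t$, and $c_1(X_0)$ corresponds to $c_1(X_t)$. Thus $X_0$ is connected, and $c_1(X_0)$ spans $H^2(X_0,\R)$. By Proposition \ref{model},
$$K_{X_0}|_E \simeq K_E \otimes (\det \Omega^1_E)^{-1} \simeq \O_E.$$
So every class in $H^2(X_0,\R)$ vanishes on a line of $E$, whereas a K\"ahler class would be positive on it. The manifold $X_0$ is Moishezon because it is bimeromorphic to $D_2$.
\end{proof}

\begin{remark}
Let $h$ be the hyperplane class of $E$. The total Chern class of $T_{X_0}|_E$ is $(1-h^2)^{m+1}$. Hence $c_1^2$ restricts to zero on $E$, and $c_2$ does not. So $c_2(Y_t)$ cannot be a rational multiple of $c_1(Y_t)^2$. For example, Fano complete intersections in projective space have no Segre degenerations.
\end{remark}

\section{Double symmetric determinantal varieties} \label{s2}

The results of this section are essentially contained in \cite{HT15,OR24}. We prove them in the form that we need.

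Put $n=m+3 \geq 5$. Let $Q$ be the vector space of quadratic forms in $x_1,\ldots,x_n$. Let $S \subset \P(Q)$ be the locus of forms of rank at most $2$. It is irreducible of dimension $2n-2$, and the forms of rank $2$ are a smooth dense open subset of it.

Let $\Mat_2$ be the space of $2 \times 2$ matrices, with the nondegenerate quadratic form $\det$. For $A=(A_1,\ldots,A_n)$ in $\M=(\Mat_2)^n$, we define
$$q(A)=\det(x_1A_1+\cdots+x_nA_n) \in Q.$$
The connected reductive group $G=(\GL_2 \times \GL_2)/\C^*$ has dimension $7$. It acts faithfully on $\Mat_2$ by $(g,h) \cdot a=gah^{-1}$, and so it acts on $\M$. Its character group is generated by $\chi(g,h)=\det g/\det h$. We have $q(\gamma A)=\chi(\gamma)q(A)$ for $\gamma \in G$, and the determinant of the action on $\Mat_2$ is $\chi^2$.

Consider the projective variety
$$T=\Proj \C[\M]^{\SL_2 \times \SL_2}.$$
Suppose that $q(A)=0$. Then the $A_i$ span an isotropic subspace of $\Mat_2$, so they have a common kernel or their images lie in a common line. In both cases a one-parameter subgroup of $\SL_2 \times \SL_2$ takes $A$ to $0$ in the limit. Hence the null cone is exactly $\{q=0\}$. It follows that $T$ is the good quotient of $\{q \neq 0\}$ by $G$, and that $q$ induces a finite morphism
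$$\nu \colon T \to \P(Q).$$
We set $H=\nu^*\O(1)$ and $T^{\circ}=T \setminus \nu^{-1}(S)$.

\begin{lemma} \label{open}
The variety $T^{\circ}$ is smooth of dimension $4n-7$. We have $-K_{T^{\circ}}=2nH$ and $H^2(T^{\circ},\Z)=\Z\, c_1(H)$.
\end{lemma}

\begin{proof}
The preimage of $T^{\circ}$ in $\M$ is the open set $U$ where $q(A)$ has rank at least $3$. For $A \in U$, the span of the $A_i$ contains a three-dimensional subspace on which $\det$ is nondegenerate. If $\gamma \in G$ fixes $A$, then $\chi(\gamma)=1$. So $\gamma$ is an isometry of $\Mat_2$ of determinant $1$ which is the identity on a nondegenerate hyperplane. Thus $\gamma=1$.

By Luna's slice theorem \cite{Lu73}, a good quotient by a reductive group with trivial stabilizers is a principal bundle. So $U \to T^{\circ}$ is a principal $G$-bundle, and $T^{\circ}$ is smooth of dimension $4n-7$. The line bundle associated to $\chi$ is $H$. The tangent bundle of $T^{\circ}$ is the quotient of the bundle associated to $\M$ by the bundle associated to the adjoint representation. These representations have determinants $\chi^{2n}$ and $1$, which gives $-K_{T^{\circ}}=2nH$.

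The complement of $U$ lies in the locus where the $A_i$ do not span $\Mat_2$. This locus has codimension $n-3 \geq 2$, and so $\pi_1(U)=\pi_2(U)=0$. As $G$ is connected, $T^{\circ}$ is simply connected, and the transgression $H^1(G,\Z) \to H^2(T^{\circ},\Z)$ is an isomorphism. Now $H^1(G,\Z)$ is the character group of $G$, and the transgression of $\chi$ is $\pm c_1(H)$.
\end{proof}

\begin{proposition}[Ottem--Rennemo] \label{fano}
Let $\Lambda \subset \P(Q)$ be a linear subspace of codimension $2n-1$ which is disjoint from $S$. Assume that $X_{\Lambda}=\nu^{-1}(\Lambda)$ is smooth of dimension $2m$. Then $X_{\Lambda}$ is a Fano manifold with $-K_{X_{\Lambda}}=H$, and
$$\Pic(X_{\Lambda})=H^2(X_{\Lambda},\Z)=\Z H.$$
\end{proposition}

\begin{proof}
Notice that $(4n-7)-(2n-1)=2m$. By adjunction $-K_{X_{\Lambda}}=H$, which is ample since $\nu$ is finite.

The subspaces $\Lambda$ as in the statement form a Zariski open subset of a Grassmannian. Over it, the $X_{\Lambda}$ are the fibers of a smooth proper family. So, to compute cohomology, we may take $\Lambda$ general.

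We use the Lefschetz theorem of Goresky and MacPherson \cite[Part II, \S1.2]{GM88} in the following form. Let $Z$ be a smooth connected variety of dimension $d$, with a morphism to a projective space whose fibers are finite. If $Z'$ is the preimage of a general linear subspace of codimension $c$, then the pair $(Z,Z')$ is $(d-c)$-connected. For $Z=T^{\circ}$ we have $d-c=2m \geq 4$. Hence $X_{\Lambda}$ is connected, and $H^2(X_{\Lambda},\Z)=\Z\, c_1(H)$ by Lemma \ref{open}. On a Fano manifold, $\Pic=H^2(\,\cdot\,,\Z)$ by Kodaira vanishing.
\end{proof}

We now describe $T$ over the form $q_0=x_1x_2$. Let $C$ be the cone of matrices $B=(B_{ij})_{3 \leq i,j \leq n}$ of rank at most $1$. It is the affine cone over the Segre embedding of $\P^m \times \P^m$. For $s=(a,b,u_3,\ldots,u_n,v_3,\ldots,v_n) \in \C^{2n-2}$, we put
$$q_s=\Big(x_1+bx_2+\sum_{i \geq 3} u_ix_i \Big)\Big(ax_1+x_2+\sum_{i \geq 3} v_ix_i\Big).$$
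The map $s \mapsto [q_s]$ is an immersion at $0$, so it is a local chart of $S$ at $[q_0]$.

\begin{lemma} \label{local}
There is a unique point $o \in T$ over $[q_0]$. The analytic germ $(T,o)$ is isomorphic to $(\C^{2n-2} \times C,0)$, in such a way that
\begin{equation} \label{chart}
\nu(s,B)=\Big[\, q_s-\sum_{i,j \geq 3} B_{ij}x_ix_j \Big].
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma \subset \M$ be the affine subspace given by
$$A_1=\begin{pmatrix} 1&0\\0&a \end{pmatrix}, \quad A_2=\begin{pmatrix} b&0\\0&1 \end{pmatrix}, \quad A_i=\begin{pmatrix} u_i&y_i\\z_i&v_i \end{pmatrix} \ \ (i \geq 3).$$
Let $A^0 \in \Sigma$ be the point where all the parameters vanish. On $\Sigma$ we have
\begin{equation} \label{qslice}
q(A)=q_s-\Big(\sum y_ix_i\Big)\Big(\sum z_ix_i\Big).
\end{equation}
The stabilizer of $A^0$ consists of the classes of the pairs $(g,g)$ with $g$ diagonal. It is a copy of $\C^*$. It preserves $\Sigma$, and acts on $s,y,z$ with weights $0,1,-1$.

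Suppose that $q(A)$ is a nonzero multiple of $q_0$. Then $A_1+A_2$ is invertible, and using $G$ we can make it the identity. Now $A_1$ has eigenvalues $1$ and $0$. After a conjugation, $A$ lies in $\Sigma$ and has $a=b=0$. By \eqref{qslice} we get $u=v=0$, and $y=0$ or $z=0$. Hence $A^0$ is in the closure of the orbit of $A$. This proves that $o$ is unique.

Let $\M_0$ be the $G$-stable affine open set where the coefficient of $x_1x_2$ in $q(A)$ is not zero. Its quotient is an open neighborhood of $o$ in $T$. The normalization above shows that the orbit of $A^0$ is
$$\{A \in \M_0 \colon \det A_1=\det A_2=0, \ A_3=\cdots=A_n=0\},$$
which is closed in $\M_0$. Its tangent space at $A^0$ consists of the vectors $(\xi A^0_i-A^0_i\eta)_i$ with $\xi,\eta \in \Mat_2$. Their first two components are
$$\begin{pmatrix} \xi_{11}-\eta_{11}&-\eta_{12}\\ \xi_{21}&0 \end{pmatrix}, \qquad \begin{pmatrix} 0&\xi_{12}\\ -\eta_{21}&\xi_{22}-\eta_{22} \end{pmatrix},$$
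and the other components are zero. So this tangent space is complementary to the one of $\Sigma$.

Thus $\Sigma$ is a slice to a closed orbit, stable under the stabilizer. By Luna's slice theorem \cite{Lu73}, the induced map from $\Sigma/\!\!/\C^*$ to $T$ is \'etale at the image of $A^0$. Finally $\Sigma/\!\!/\C^*=\C^{2n-2} \times C$ with $B_{ij}=y_iz_j$, and \eqref{chart} follows from \eqref{qslice}.
\end{proof}

\section{Non-projective limits} \label{s3}

We now move the subspace $\Lambda$ of Proposition \ref{fano} until it meets $S$ at one point.

\begin{theorem} \label{main}
For every $m \geq 2$ there is a proper holomorphic submersion $\X \to \D$ of relative dimension $2m$ such that
\begin{enumerate}
\item For $t \neq 0$, the fiber $X_t$ is a Fano manifold with $\Pic(X_t)=\Z K_{X_t}$.
\item The fiber $X_0$ is a Moishezon manifold which is not K\"ahler. It contains a copy of $\P^m$ with normal bundle $\Omega^1_{\P^m}$, whose lines are zero in $H_2(X_0,\R)$.
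\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{model} and Corollary \ref{nonkahler}, it is enough to construct a Segre degeneration whose smooth fibers are as in Proposition \ref{fano}.

\medskip
\textbf{(I) The pencil.} Let $W \subset Q$ be a general vector subspace of codimension $2n-2=\dim S$. Then $\P(W)$ meets $S$ transversally in a nonempty finite set of forms of rank $2$. By Bertini's theorem, $Y=\nu^{-1}(\P(W))$ is smooth of dimension $2m+1$ along $T^{\circ}$. After a linear change of the variables $x_i$, we may assume that $q_0 \in W$. So $o \in Y$.

Let $\ell$ be a general linear form on $Q$ with $\ell(q_0)=0$, and let $\ell'$ be a linear form with $\ell'(q_0)=1$. We regard both as sections of $H$. The divisor $Z=\{\ell=0\} \subset Y$ meets $\nu^{-1}(S)$ only at $o$. By Bertini's theorem, $Z \setminus \{o\}$ is smooth of dimension $2m$. We define
$$\Y'=\{(p,t) \in Y \times \D \colon \ell(p)=t\,\ell'(p)\}.$$
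The projection $\Y' \to \D$ is proper with central fiber $Z$, and it is smooth along $Z \setminus \{o\}$. Near $(o,0)$, the space $\Y'$ is the graph of the function $\ell/\ell'$ on $Y$.

\medskip
\textbf{(II) The singular point.} We use the coordinates $(s,B)$ of Lemma \ref{local}. Substituting \eqref{chart} into the $2n-2$ linear equations of $W$, we get the equations of $Y$. Their Jacobian matrix with respect to $s$ is invertible at the origin, because $\P(W)$ is transversal to $S$. By the implicit function theorem, they are equivalent to $s=\sigma(B)$. Here $\sigma$ is holomorphic near $0$ in the space of all matrices $B$, and $\sigma(0)=0$. Therefore
$$(\Y',(o,0)) \simeq (Y,o) \simeq (C,0).$$

We now compute the function $t$ on this germ. Write $Q=Q' \oplus Q''$, where $Q'$ consists of the forms in the ideal $(x_1,x_2)$, and $Q''$ consists of the forms in $x_3,\ldots,x_n$. The subspace $Q'$ is the tangent space at $q_0$ of the cone over $S$. So transversality says that the projection $\pr \colon W \to Q''$ is surjective with kernel $\C q_0$. Hence $\ell|_W=\ell'' \circ \pr$, where $\ell''$ is a general linear form on $Q''$. In particular the symmetric matrix $c_{ij}=-\ell''(x_ix_j)$, with $3 \leq i,j \leq n$, is invertible.

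At a point of $Y$ near $o$, the form $q=q_s-\sum B_{ij}x_ix_j$ lies in $W$, and
$$\pr(q)=\Big(\sum u_ix_i\Big)\Big(\sum v_ix_i\Big)-\sum B_{ij}x_ix_j.$$
Since $s=\sigma(B)$, the first term has order at least $2$ in $B$. Also $\ell'(q)=1+O(|B|)$. We conclude that
\begin{equation} \label{linear}
t=\frac{\ell(q)}{\ell'(q)}=\sum_{i,j} c_{ij}B_{ij}+O(|B|^2).
\end{equation}

\medskip
\textbf{(III) The blow-up.} Let $\Y$ be the blow-up of $\Y'$ at $(o,0)$. The blow-up of $C$ at its vertex is the total space of $\O(-1,-1)$ over $D_1=\P^m \times \P^m$. In its standard charts we have $B_{ij}=r\,y_iz_j$, where one $y_i$ and one $z_j$ are equal to $1$, and $D_1=\{r=0\}$. By \eqref{linear},
$$t=r\Big(\sum_{i,j} c_{ij}y_iz_j+r\,g\Big)$$
for a holomorphic function $g$. As $(c_{ij})$ is invertible, the equation $\sum c_{ij}y_iz_j=0$ defines a smooth divisor of type $(1,1)$ on $D_1$.

So $\Y$ is smooth along the central fiber, and the divisor of $t$ is $D_1+D_2$, where $D_2$ is the strict transform of $Z$. Moreover $D_2$ is smooth and projective, and it meets $D_1$ transversally along this divisor of type $(1,1)$. After shrinking $\D$, the map $\Y \to \D$ is a Segre degeneration.

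For $t \neq 0$, its fiber is $\nu^{-1}(\Lambda_t)$ with $\Lambda_t=\P(W) \cap \{\ell=t\ell'\}$, and this fiber is smooth of dimension $2m$. The subspace $\Lambda_t$ does not contain $[q_0]$. For small $t$ it also misses the other points of $\P(W) \cap S$, since $\ell$ does not vanish at them. So Proposition \ref{fano} applies.
\end{proof}

\begin{corollary}
In every even dimension at least $4$, there is a non-projective Moishezon manifold which is diffeomorphic to a Fano manifold of Picard number one. \qed
\end{corollary}

\section{An explicit example in a Grassmannian} \label{s4}

Let $V=\C^7$, let $\Gr=\Gr(2,V)$, and let $L$ be the Pl\"ucker line bundle. The sections of $L$ are the $2$-forms on $V$. We have $\dim \Gr=10$ and $-K_{\Gr}=7L$. So a smooth fourfold cut out by six sections of $L$ is Fano, with anticanonical bundle $L$; it appears in K\"uchle's list \cite{Ku95}. By the Lefschetz hyperplane theorem and Poincar\'e duality, it has Picard group $\Z L$ and torsion-free cohomology.

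\begin{theorem} \label{grass}
Let $\varphi \in \bigwedge^3 V^{\vee}$, $w_1,\ldots,w_6 \in V$, and $\omega_1,\ldots,\omega_6 \in \bigwedge^2V^{\vee}$ be general. For small $t \neq 0$, let $X_t \subset \Gr(2,7)$ be the zero locus of the six $2$-forms
$$\varphi(\cdot,\cdot,w_i)+t\,\omega_i, \qquad i=1,\ldots,6.$$
Then the $X_t$ are Fano fourfolds of Picard number one, and they have a smooth limit $X_0$ which is not K\"ahler.
\end{theorem}

\begin{proof}
Again it is enough to find a Segre degeneration with fibers $X_t$, now with $m=2$.

\medskip
\textbf{(I) The base locus.} Let $\mathcal{U}$ be the tautological subbundle on $\Gr$, and let $\mathcal{U}^{\perp} \subset V^{\vee} \otimes \O$ be its annihilator. A $3$-form $\varphi$ defines a section of the rank $5$ bundle $\mathcal{U}^{\perp} \otimes L$ by $u \wedge v \mapsto \varphi(u,v,\cdot)$. These sections generate the bundle. So for general $\varphi$ the zero locus $\Gamma$ is smooth of dimension $5$. (It is the adjoint variety of $G_2$; see \cite{Mu89}.)

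The scheme $\Gamma$ is the base scheme of the linear system of the forms $\varphi(\cdot,\cdot,w)$ with $w \in V$. Let $\widetilde{\Gr}$ be the blow-up of $\Gr$ along $\Gamma$, with exceptional divisor $F$. The linear system embeds $\widetilde{\Gr}$ in $\Gr \times \P(V^{\vee})$. The second projection is a morphism
$$p \colon \widetilde{\Gr} \to \P(V^{\vee})=\P^6, \qquad \langle u,v \rangle \mapsto [\varphi(u,v,\cdot)].$$

\medskip
\textbf{(II) The total space.} Let $\B$ be the blow-up of $\Gr \times \C$ along $\Gamma \times \{0\}$, with exceptional divisor $D$. The divisor of $t$ on $\B$ is $\widetilde{\Gr}+D$. Its two components are smooth and projective, and they meet transversally along $F$.

The line bundle $M=L(-D)$ on $\B$ is generated by the sections $\varphi(\cdot,\cdot,w)+t\omega$, where $w \in V$ and $\omega \in \bigwedge^2V^{\vee}$. Let $\Y \subset \B$ be the zero locus of the six general such sections in the statement. We put
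$$D_1=\Y \cap \widetilde{\Gr}, \qquad D_2=\Y \cap D.$$
We apply Bertini's theorem on each of $\B$, $\widetilde{\Gr}$, $D$, and $F$. It shows that $\Y$ is smooth of dimension $5$, and that $D_1$ and $D_2$ are smooth divisors in $\Y$ meeting transversally. The divisor of $t$ on $\Y$ is $D_1+D_2$, and the fiber over $t \neq 0$ is $X_t$.

\medskip
\textbf{(III) The component $D_1$.} As sections of $M$, the $t\omega_i$ vanish on $\widetilde{\Gr}$. Hence $D_1=p^{-1}([\alpha])$, where $\alpha \in V^{\vee}$ has kernel $V'=\langle w_1,\ldots,w_6 \rangle$. In particular $D_1$ is embedded in $\Gr$, and $M|_{D_1}$ is trivial. Since $D_1 \cap F$ is a divisor in $D_1$, the variety $D_1$ is the closure in $\Gr$ of the set
$$D_1 \setminus F=\{\langle u,v \rangle \colon \varphi(u,v,\cdot) \text{ is a nonzero multiple of } \alpha\}.$$
The linear form $\varphi(u,v,\cdot)$ vanishes at $u$ and at $v$. So this set is $R \setminus \Gamma$, where
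$$R=\{\langle u,v \rangle \subset V' \colon \varphi(u,v,\cdot)|_{V'}=0\}.$$

The restriction $\varphi|_{V'}$ is a general $3$-form on a space of dimension $6$. It is classical that such a form is the sum of volume forms on the summands of a decomposition $V'=V_1 \oplus V_2$ with $\dim V_1=\dim V_2=3$; see \cite[\S2]{Hit00}. Write $u=u_1+u_2$ and $v=v_1+v_2$ accordingly. Then $\varphi(u,v,\cdot)|_{V'}=0$ if and only if $u_1 \wedge v_1=u_2 \wedge v_2=0$. This says that $\langle u,v \rangle$ is the sum of a line in $V_1$ and a line in $V_2$. Therefore
$$R=\P(V_1) \times \P(V_2), \qquad L|_R=\O(1,1).$$

Fix $e \in V \setminus V'$. The $2$-form $\varphi(\cdot,\cdot,e)$ on $V'$ can be chosen independently of $\varphi|_{V'}$. So for general $\varphi$ it does not vanish on $V_1 \times V_2$, and $R$ is not contained in $\Gamma$. It follows that $D_1=R \simeq \P^2 \times \P^2$. Finally, since $M|_{D_1}$ is trivial,
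$$\O_{\Y}(D_2)|_{D_1} \simeq L|_{D_1} \simeq \O(1,1).$$
So $\Y$ is a Segre degeneration over a small disk. We conclude by Proposition \ref{model} and Corollary \ref{nonkahler}.
\end{proof}

\begin{remark}
In Theorems \ref{main} and \ref{grass}, the bundle $-K_{X_0}$ is still base point free and big. In both constructions $\Y$ carries a globally generated line bundle, namely $H$ or $M$, which is trivial on $D_1$ and anticanonical on $Y_t$. One of its sections trivializes it near $D_1$, and so it descends to a globally generated line bundle on $\X$. The restriction to $X_0$ has first Chern class $c_1(X_0)$. As $X_0$ is Moishezon with $b_1=0$, we have $H^1(X_0,\O_{X_0})=0$, and so this restriction is $-K_{X_0}$. It is big because $(-K_{X_0})^{2m}=(-K_{X_t})^{2m}>0$. Thus the question has a negative answer even if one assumes that the anticanonical bundle of the limit is base point free.
\end{remark}

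\end{document}
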